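\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^{n}}
\newcommand{\sn}{\mathbb S^{n}}
\newcommand{\no}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\tr}{tr}

\title[Convexity constraint]{Calder\'on--Zygmund estimates under a convexity constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove $W^{2,p}$ estimates for minimizers of elliptic variational problems in the class of convex functions, in every dimension and for all $1\le p\le\infty$.
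We also prove the corresponding curvature estimates for convex bodies that almost minimize the perimeter among convex bodies.
Both follow from a general theorem on quasiminimizers, obtained by cutting off a sparse family of caps simultaneously.
A global gradient estimate for data in divergence form is included.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\rn$ be bounded, open and convex. Consider the problem of minimizing
\begin{equation}\label{model}
\int_\Omega \tfrac12|\nabla v|^2+fv\,dx
\end{equation}
among convex functions $v$.
Without the constraint, a minimizer $u$ solves $\Delta u=f$, and the Calder\'on--Zygmund inequality gives $u\in W^{2,p}_{loc}$ whenever $f\in L^p$ and $1<p<\infty$.
With the constraint, the equation contains a Lagrange multiplier, which is the double divergence of a matrix valued measure \cite{Lions}.
The graph of $u$ typically contains segments, and along them the equation holds only in an averaged sense.

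Problems of this kind appear in the screening model of Rochet and Chon\'e \cite{RC} and in shape optimization.
Carlier and Lachand-Robert \cite{CLR} proved $C^1$ regularity of minimizers.
Caffarelli, Carlier and Lions \cite{CCL} proved local $C^{1,1-n/p}$ regularity for \eqref{model} when $f\in L^p$ and $p>n$; for this unpublished work we rely on the account in \cite{LP}.
Interior $C^{1,1}$ regularity for principal--agent problems is due to McCann, Rankin and Zhang \cite{MRZ}.
For convex bodies that almost minimize the perimeter, Lamboley and Prunier \cite{LP} obtained $C^{1,1}$ regularity in every dimension under a bounded forcing term.
With forcing in $L^p$, Lamboley, Novruzi and Pierre \cite{LNP} obtained $W^{2,p}$ regularity for planar bodies, where there is only one independent variable.

These results leave open whether the Calder\'on--Zygmund inequality itself survives the constraint when $n\ge2$.
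The H\"older estimates for $p>n$ would follow from it by Morrey's embedding, but they do not imply it, and they say nothing when $p\le n$.
We answer the question affirmatively for all $p$.

The first theorem concerns functions.
We write $\Omega_d=\{x\in\Omega:\dist(x,\partial\Omega)>d\}$ and denote the diameter of $\Omega$ by $D$.
Elliptic Lagrangians and their data $(\sigma,\Lambda,g)$ are introduced in Definition \ref{def:lagrangian}.
For \eqref{model} one can take $\sigma=1$, $\Lambda=2m$ and $g=0$ at level $m$.

\begin{theorem}\label{thm:functions}
Let $F$ be an elliptic Lagrangian in $\Omega$, let $Y\subset\rn$ be closed and convex, and let $u_0:\Omega\to[-\infty,\infty)$.
Let $\mathcal K$ be either the class
\[
\{v\in W^{1,1}(\Omega): v \text{ is convex},\ v\ge u_0,\ \nabla v\in Y \text{ a.e.}\}
\]
or its intersection with $W^{1,1}_0(\Omega)$.
Let $f\in L^1(\Omega)$, and let $u$ minimize
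\[
\int_\Omega F(x,\nabla v)+fv\,dx
\]
among the $v\in\mathcal K$ for which both terms are integrable.
Let $d>0$, let $m=\no{\nabla u}_{L^\infty(\Omega_{d/4})}$, and let $(\sigma,\Lambda,g)$ be data of $F$ at level $m$.

If $1\le p\le\infty$ and $f_+,g\in L^p(\Omega)$, then $u\in W^{2,p}(\Omega_d)$ and
\[
\no{\nabla^2u}_{L^p(\Omega_d)}\le \frac C\sigma\no{f_++g}_{L^p(\Omega)}+\frac Cd\Big(m+\frac\Lambda\sigma\Big)|\Omega|^{1/p},
\]
where $C=C(n,D/d)$.
\end{theorem}

The constant does not depend on $p$.
For $p=1$, the statement includes the fact that the Hessian measure of $u$ has no singular part.
For $p>n$, we recover the H\"older exponent of \cite{CCL}.
The integrability is optimal, since $\Delta u=f$ whenever the unconstrained minimizer of \eqref{model} happens to be convex.
The estimate is an interior one, and we do not treat non-zero Dirichlet data.

In the screening model, the theorem says that the assignment of products to consumers is as regular in the Sobolev scale as the density of consumers.

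\begin{corollary}\label{cor:RC}
Let $1\le p\le\infty$, and let $w\in W^{1,p}(\Omega)$ be bounded above and below by positive constants.
If $u$ minimizes
\[
\int_\Omega\big(\tfrac12|\nabla v|^2-x\cdot\nabla v+v\big)w\,dx
\]
among convex $v\ge0$ with gradient in a closed convex set $Y$, then $u\in W^{2,p}_{loc}(\Omega)$.
\end{corollary}

Our second theorem is the counterpart in all dimensions of the planar $W^{2,p}$ regularity in \cite{LNP}.
Its case $p=\infty$ is the $C^{1,1}$ regularity of \cite{LP}.
For a convex body $K\subset\R^{n+1}$ with the origin in its interior, $P(K)$ is the perimeter and $\rho_K:\sn\to(0,\infty)$ is the radial function.

\begin{theorem}\label{thm:bodies}
Let $K\subset\R^{n+1}$ be a convex body with $B_{r_0}\subset K\subset B_{R_0}$.
Let $1\le p\le\infty$, $0\le f\in L^p(\sn)$ and $\varepsilon_1\in(0,1)$.
Assume that
\[
P(K)\le P(K')+\int_{\sn}f\,(\rho_K-\rho_{K'})
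\]
for all convex bodies $K'$ with $(1-\varepsilon_1)K\subset K'\subset K$.

Then $\partial K$ is locally the graph of a $W^{2,p}$ function, and its second fundamental form satisfies
\[
\no{\mathrm{II}}_{L^p(\partial K)}\le C\big(1+\no f_{L^p(\sn)}\big),
\]
where $C=C(n,r_0,R_0)$.
\end{theorem}

Exponents close to one are the relevant ones for convex charged drops, because the electric field of a convex conductor may be unbounded.
Goldman, Novaga and Ruffini \cite{GNR} proved $C^{1,1}$ regularity of such drops in the plane.
In higher dimensions we obtain the following, where $\capa$ is the Newtonian capacity.

\begin{corollary}\label{cor:drops}
Let $n\ge2$ and $\beta>0$.
If $K$ minimizes $P(K)+\beta/\capa(K)$ among convex bodies of a given volume in $\R^{n+1}$, then $\partial K$ is of class $W^{2,q}$ for some $q>1$.
\end{corollary}

Finally, for data in divergence form there is a first order estimate that holds up to the boundary.
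It says that the $L^2$ projection onto gradients of convex functions is bounded in $L^p$ for $p\ge2$.

\begin{theorem}\label{thm:projection}
Let $0\le w\in L^1(\Omega)$, $2\le p<\infty$ and $H\in L^p(w\,dx;\rn)$.
If $u$ minimizes $\int_\Omega|\nabla v-H|^2w\,dx$ among convex functions on $\Omega$, then
\[
\no{\nabla u}_{L^p(w\,dx)}\le(2p-3)\no H_{L^p(w\,dx)}.
\]
\end{theorem}

Let us describe the proof of the second order estimates.
The basic competitor comes from \cite{CLR,CCL}: one replaces $u$ by $\max(u,\ell)$, where $\ell$ is affine.
This bounds the curvature of $u$ by an average of $f$ over the cap $\{u<\ell\}$.
Caps can be long and thin, and arbitrarily many of them can pass through one point, so these bounds cannot simply be added.

Instead, we select caps by a stopping time, rescale the cuts to a common depth, and make all of them at once.
The cost is then an integral of $f$ over the \emph{union} of the caps, in which overlaps are counted once.
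The gain is a \emph{sum} over the caps, because the family is sparse in the sense of \cite{LN}: each cap has a core occupying a fixed fraction of its volume, and the cores are disjoint.

Local comparison problems along a sparse family of cubes are used for unconstrained equations in \cite{SWW}.
Our cores are versions of the regions of Macbeath \cite{Mac}, whose covering properties go back to \cite{ELR}.
The caps are variants of Caffarelli's centred sections \cite{Caf}.
Stopping times on sections, combined with averages of the Hessian, are familiar from the Monge--Amp\`ere equation \cite{DPF}; here no bound on $\det\nabla^2u$ is available.

\section{Preliminaries}

\subsection{Notation and generalities}
Throughout, $\Omega\subset\rn$ is bounded, open and convex, $n\ge1$, and $B_r$ is the closed ball of radius $r$ about the origin.
The Hessian of a convex function $u$ is a measure with values in the non-negative symmetric matrices.
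Hence $\Delta u$ is a non-negative measure and $|\nabla^2u|\le\Delta u$.
We write
\[
\delta_zu(x)=\tfrac12\big(u(x+z)+u(x-z)\big)-u(x).
\]

Suppose that $S\subset\Omega$ is convex and contains a point $x\in\Omega_d$.
The distance to $\partial\Omega$ is concave in $\Omega$, so $x+(1-\tau/d)(S-x)\subset S\cap\Omega_\tau$ for $0<\tau<d$.
Therefore
\begin{equation}\label{layer}
|S\setminus\Omega_\tau|\le \frac{n\tau}d|S|.
\end{equation}

If $\phi_1,\phi_2\ge0$ are functions on two measure spaces, then
\begin{equation}\label{majorization}
\int(\phi_1-t)_+\le\int(\phi_2-t)_+\ \text{ for all }t>0
\quad\Longrightarrow\quad\no{\phi_1}_p\le\no{\phi_2}_p
\end{equation}
for every $1\le p\le\infty$.
For $1<p<\infty$, multiply by $t^{p-2}$ and integrate in $t$.
For $p=1$ let $t\to0$, and for $p=\infty$ let $t$ decrease to $\no{\phi_2}_\infty$.

\subsection{Quasiminimizers}

\begin{definition}\label{def:lagrangian}
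A function $F:\Omega\times\rn\to\R$ is an \emph{elliptic Lagrangian} if it is integrable in $x$, convex and $C^1$ in $\xi$, and $a=\nabla_\xi F$ has the following property.
For every $m>0$ there are $\sigma,\Lambda>0$ and $0\le g\in L^1(\Omega)$ such that, whenever $|\xi|,|\eta|\le2m$,
\begin{itemize}
\item $|a(x,\xi)|\le\Lambda$ for $x\in\Omega$;
\item $(a(x,\xi)-a(x,\eta))\cdot(\xi-\eta)\ge\sigma|\xi-\eta|^2$ for $x\in\Omega$;
\item $\dive_xa(\cdot,\xi)\ge-g$ in the sense of distributions.
\end{itemize}
We call $(\sigma,\Lambda,g)$ \emph{data of $F$ at level $m$}.
\end{definition}

The next definition keeps only the competitors that the proof uses.

\begin{definition}\label{def:quasi}
Let $Y\subset\rn$ be closed and convex, and let $\Gamma:(0,\infty)\to[0,\infty)$ be non-increasing.
Let $u\in W^{1,1}(\Omega)$ be convex, with $\nabla u\in Y$ a.e.\ and $F(\cdot,\nabla u)\in L^1(\Omega)$.
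Given $\varepsilon_0>0$, a \emph{cut} is a convex Lipschitz function $V:\rn\to\R$ with $\nabla V\in Y$ a.e.\ and $V\le u+\varepsilon_0$ in $\Omega$.

We call $u$ a \emph{$\Gamma$-quasiminimizer} if, for some $\varepsilon_0>0$,
\begin{equation}\label{quasi}
\int_\Omega F(x,\nabla u)\,dx\le\int_\Omega F(x,\nabla v)\,dx+s\no{v-u}_{L^1(\Omega)}+\Gamma(s)\no{v-u}_{L^\infty(\Omega)}
\end{equation}
for all $s>0$ and all $v=\max(u,V)$ with $V$ a cut.
This is the \emph{free case}.
In the \emph{Dirichlet case}, we assume that $u\le0$ and $0\in Y$, and cuts must also satisfy $V\le0$ in $\Omega$.
\end{definition}

Given data $(\sigma,\Lambda,g)$, we set
\[
\Gamma^*(s)=\Gamma(s)+\int_\Omega(g-s)_+\,dx.
\]

\begin{lemma}\label{lem:comparison}
Let $u$ be a $\Gamma$-quasiminimizer and let $(\sigma,\Lambda,g)$ be data at level $m$.
Let $V$ be a cut with $|\nabla V|\le m$, and put $\psi=(V-u)_+$ in $\Omega$.
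Then, for all $s>0$,
\[
\sigma\int_\Omega\psi\,d\Delta V\le2s\no\psi_{L^1}+\Gamma^*(s)\no\psi_{L^\infty}
+\Lambda\limsup_{\tau\to0}\frac1\tau\int_{\Omega\setminus\Omega_{2\tau}}\psi\,dx.
\]
\end{lemma}

\begin{proof}
Put $b=a(\cdot,\nabla V)$, so that $|b|\le\Lambda$. We claim that
\begin{equation}\label{divb}
\dive b\ge\sigma\Delta V-g\quad\text{in }\Omega.
\end{equation}
Mollify $a$ in both variables, and mollify $V$ and $g$.
The symmetric part of $\nabla_\xi a_\epsilon$ is at least $\sigma I$, and $\nabla^2V_\epsilon$ is symmetric and non-negative. Thus
\[
\dive\big[a_\epsilon(x,\nabla V_\epsilon)\big]
=\tr(\nabla_\xi a_\epsilon\nabla^2V_\epsilon)+\dive_xa_\epsilon\ge\sigma\Delta V_\epsilon-g_\epsilon .
\]
At every Lebesgue point of the map $x\mapsto a(x,\cdot)\in C(B_{2m};\rn)$, we have $a_\epsilon(x,\cdot)\to a(x,\cdot)$ uniformly on $B_m$.
Also $\nabla V_\epsilon\to\nabla V$ a.e. Dominated convergence gives \eqref{divb}.

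Let $v=\max(u,V)=u+\psi$.
We have $\nabla v=\nabla V$ on $\{\psi>0\}$ and $\nabla\psi=0$ a.e.\ elsewhere.
Convexity of $F$ gives $F(x,\nabla u)\ge F(x,\nabla v)-b\cdot\nabla\psi$, so \eqref{quasi} implies
\begin{equation}\label{minty}
-\int_\Omega b\cdot\nabla\psi\,dx\le s\no\psi_{L^1}+\Gamma(s)\no\psi_{L^\infty}.
\end{equation}
Let $\zeta_\tau=\min\big(1,(\dist(\cdot,\partial\Omega)/\tau-1)_+\big)$.
The function $\zeta_\tau\psi$ is non-negative, Lipschitz and compactly supported in $\Omega$.
Testing \eqref{divb} with it gives
\[
\sigma\int_\Omega\zeta_\tau\psi\,d\Delta V\le-\int_\Omega\zeta_\tau b\cdot\nabla\psi\,dx
+\frac\Lambda\tau\int_{\Omega\setminus\Omega_{2\tau}}\psi\,dx+\int_\Omega g\psi\,dx .
\]
Let $\tau\to0$, recalling that $\nabla\psi\in L^1$.
The lemma follows from \eqref{minty} and $g\psi\le s\psi+(g-s)_+\no\psi_{L^\infty}$.
\end{proof}

\subsection{Sections and caps}\label{s:sections}
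In this subsection $U:\rn\to\R$ is convex.
For $x\in\rn$ and $h>0$, define
\[
M(x,h)=\{z\in B_D:\delta_zU(x)\le h\}.
\]
The function $z\mapsto\delta_zU(x)$ is convex, even and zero at the origin.
Hence $M(x,h)$ is a compact, convex, symmetric neighbourhood of the origin, and
\begin{equation}\label{heights}
M(x,h)\subset M(x,th)\subset tM(x,h),\qquad t\ge1.
\end{equation}

Adding an affine function to $U$ changes neither $M(x,h)$ nor $\Delta U$.
We say that $U$ is \emph{normalized at $x$} when a supporting affine function at $x$ has been subtracted.
In that case $U\ge U(x)=0$ everywhere, and $U\le2h$ on $x+M(x,h)$.

\begin{lemma}\label{lem:slow}
If $y\in x+\frac15M(x,h)$, then $\frac23M(x,h)\subset M(y,h)\subset2M(x,h)$.
\end{lemma}

\begin{proof}
Normalize $U$ at $x$. Let $z,z'\in M(x,h)$, $0<t<1$ and $y=x+tz$. Since
\[
y\pm(1-t)z'=t(x+z)+(1-t)(x\pm z')
\]
and $U(y)\ge0$, we have $\delta_{(1-t)z'}U(y)\le2th+(1-t)h$.
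By \eqref{heights},
\[
\frac{1-t}{1+t}M(x,h)\subset M(y,h).
\]
The value $t=1/5$ gives the first inclusion.
It follows that $x\in y+\frac3{10}M(y,h)$.
Exchanging $x$ and $y$ and taking $t=3/10$ gives the second inclusion.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $N$ be compact, convex and symmetric, with $B_R\subset N\subset M(x,h)$, and let $\no\cdot_N$ be the norm with unit ball $N$.
If $U$ is normalized at $x$, then
\begin{equation}\label{lipschitz}
|U(y)-U(y')|\le4h\no{y-y'}_N,\qquad y,y'\in x+\tfrac12N.
\end{equation}
Moreover,
\begin{equation}\label{upper}
\Delta U\big(x+\tfrac14N\big)\le16hR^{-2}|N|.
\end{equation}
\end{lemma}

\begin{proof}
If $y\in x+\frac12N$, $\xi\in\partial U(y)$ and $z\in N$, then
\[
\tfrac12\xi\cdot z\le U(y+z/2)-U(y)\le2h.
\]
This proves \eqref{lipschitz}, and also that $|\nabla U|\le4h/R$ on $x+\frac12N$.
The function $\zeta(y)=\min\big(1,(2-4\no{y-x}_N)_+\big)$ equals one on $x+\frac14N$, vanishes outside $x+\frac12N$, and satisfies $|\nabla\zeta|\le4/R$.
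Now \eqref{upper} follows from $\int\zeta\,d\Delta U=-\int\nabla U\cdot\nabla\zeta\,dx$.
\end{proof}

The next lemma produces a cap comparable to $x+M(x,h)$ while respecting the side constraints.
Given $d$ with $\Omega_d\ne\varnothing$, set
\begin{equation}\label{constants}
A=n\big(1+2(n+1)D/d\big),\qquad\theta=\frac d{32AD}.
\end{equation}

\begin{lemma}\label{lem:caps}
Suppose that $\nabla U\in Z$ a.e., where $Z$ is compact and convex.
For $x\in\Omega_d$ and $h>0$, there is an affine function $\ell$ with $\nabla\ell\in Z$ such that
\begin{enumerate}
\item[(i)] $\ell-U\le Ah$ in $\Omega$;
\item[(ii)] $\{y\in\Omega:\ell(y)>U(y)\}\subset x+AM(x,h)$;
\item[(iii)] $\ell-U\ge h/2$ on $x+\theta M(x,h)$.
\end{enumerate}
If also $0\in Z$, $U\le0$ in $\Omega$ and $(n+2)h\le|U(x)|$, then we may take $\ell\le0$ in $\Omega$.
\end{lemma}

\begin{proof}
Let $B$ be the open ball of radius $D$ about $x$, so that $\Omega\subset B$. Put
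\[
\ell_\xi(y)=U(x)+h+\xi\cdot(y-x),\qquad S_\xi=\{y\in B:\ell_\xi(y)>U(y)\},
\]
and $J(\xi)=\int_B(\ell_\xi-U)_+\,dy$.
The function $J$ is convex and coercive.
Since $\ell_\xi-U$ is concave and positive at $x$, its zero set is null.
Hence $J$ is differentiable, with
\[
\nabla J(\xi)=\int_{S_\xi}(y-x)\,dy.
\]

We check that $J$ has a minimizer in $Z$.
Let $\xi\notin Z$, let $\xi'$ be the nearest point of $Z$, and let $e=(\xi-\xi')/|\xi-\xi'|$.
Then $\partial_eU\le\xi'\cdot e$, so for $t\ge0$ the function $\ell_{\xi'+te}-U$ is non-decreasing in the direction $e$.
Thus $S_{\xi'+te}$ meets each chord of $B$ parallel to $e$ in a terminal subinterval.
These chords are symmetric about the hyperplane $(y-x)\cdot e=0$, whence $e\cdot\nabla J(\xi'+te)\ge0$.
It follows that $J(\xi')\le J(\xi)$.

Let $\xi\in Z$ minimize $J$ over $\rn$.
Then $x$ is the centroid of the convex set $S_\xi$.
By Minkowski's theorem on centroids \cite[Section 2.3]{Sch},
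\[
x-\tfrac1n(S_\xi-x)\subset\overline{S_\xi}.
\]
For $y\in S_\xi$ and $z=(y-x)/n$, both points $x\pm z$ therefore lie in $\overline{S_\xi}$, and so $\delta_zU(x)\le h$.
Also $x=\frac1{n+1}y+\frac n{n+1}(x-z)$, so concavity gives $(\ell_\xi-U)(y)\le(n+1)h$.
We have shown that
\begin{equation}\label{centred}
S_\xi\subset x+nM(x,h),\qquad \ell_\xi-U\le(n+1)h\ \text{ in }B.
\end{equation}
Hence $\ell=\ell_\xi$ satisfies (i) and (ii).

Under the additional assumptions, we modify $\ell_\xi$.
For $y\in\Omega$, prolong the segment from $y$ to $x$ by the length $d$.
Convexity and $U\le0$ then give
\begin{equation}\label{harnack}
|U(y)|\le\frac Dd|U(x)|.
\end{equation}
Set
\[
t=\frac{(n+1)h}{|U(x)|+nh}\le\frac12,\qquad \ell=(1-t)\big(\ell_\xi-(n+1)h\big).
\]
Then $\nabla\ell\in Z$, and $\ell\le0$ in $\Omega$ by \eqref{centred}.
In $\Omega$ we have
\[
\ell-U=(1-t)\big(\ell_\xi-U-(n+1)h\big)+t|U|,
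\]
and this equals $h$ at $x$.
With $A_1=(n+1)D/d$, inequality \eqref{harnack} gives $t|U|\le A_1h$, which proves (i).
If $y\in\Omega$ and $\ell(y)>U(y)$, then $(\ell_\xi-U)(y)>-2A_1h$.
By concavity, $x+(y-x)/(1+2A_1)\in S_\xi$, and (ii) follows from \eqref{centred}.

In both cases $k=\ell-U$ is concave and $k(x)=h$.
Let $z\in\frac dDM(x,h)$. Then $x\pm z\in\Omega$ and
\[
k(x+z)+k(x-z)=2h-2\delta_zU(x)\ge0.
\]
By (i), $k(x+z)\ge-Ah$.
Concavity now gives $k\big(x+z/(32A)\big)\ge h/2$, which is (iii).
\end{proof}

\section{A general result}

The second order results of the introduction are all deduced from the following theorem.

\begin{theorem}\label{thm:general}
Let $u$ be a $\Gamma$-quasiminimizer for an elliptic Lagrangian $F$, in the free case or in the Dirichlet case.
Let $\Omega_d\ne\varnothing$, let $m=\no{\nabla u}_{L^\infty(\Omega_{d/4})}>0$, and let $(\sigma,\Lambda,g)$ be data at level $m$.

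There is $C=C(n,D/d)\ge1$ such that, for all
\[
\lambda\ge\lambda_0:=\frac Cd\Big(m+\frac\Lambda\sigma\Big)
\]
and all Borel sets $G\subset\Omega_d$,
\begin{equation}\label{general}
\Delta u(G)\le C\lambda|G|+\frac C\sigma\Gamma^*\Big(\frac{\sigma\lambda}C\Big).
\end{equation}
If $\Gamma(s)\to0$ as $s\to\infty$, then $u\in W^{2,1}(\Omega_d)$ and
\begin{equation}\label{tail}
\int_{\Omega_d}(\Delta u-C\lambda)_+\,dx\le\frac C\sigma\Gamma^*\Big(\frac{\sigma\lambda}C\Big),\qquad\lambda\ge\lambda_0.
\end{equation}
\end{theorem}

If $m=0$, then $u$ is constant in $\Omega_d$ and there is nothing to estimate.
We keep the hypotheses of the theorem for the rest of the section.

Let $U$ be the supremum of all affine functions that support $u$ at some point of $\Omega_{d/4}$.
Their slopes lie in $Z=Y\cap B_m$.
So $U$ is convex on $\rn$, its gradient lies in $Z$ a.e., and
\[
U\le u\ \text{ in }\Omega,\qquad U=u\ \text{ in }\Omega_{d/4}.
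\]
We apply Section \ref{s:sections} to this function, with $A$ and $\theta$ as in \eqref{constants}. Put
\[
\kappa=\theta/2,\qquad c_0=(\kappa^2/16)^n,
\]
and define the open set
\[
E_\lambda=\{x\in\Omega_d:\delta_zU(x)>\lambda|z|^2\text{ for some }z\in\rn\}.
\]
The first step is a stopping time argument on $E_\lambda$. It does not use minimality.

\begin{lemma}\label{lem:stopping}
Let $\lambda\ge m/(\kappa D)$.
There are at most countably many points $x_i\in E_\lambda$ and heights $0<h_i\le m^2/(\kappa^2\lambda)$ such that, with $M_i=M(x_i,h_i)$ and $Q_i=x_i+\theta M_i$,
\begin{enumerate}
\item[(a)] the sets $Q_i$ are pairwise disjoint and contained in $\Omega_{d/2}$;
\item[(b)] $\Delta U(Q_i)\ge c_0\lambda|M_i|$ for every $i$;
\item[(c)] $\Delta U(E_\lambda)\le16\lambda\sum_i|M_i|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in E_\lambda$.
The function $\omega(r)=\max_{|z|\le r}\delta_zU(x)$ is continuous and satisfies $\omega(r)\le mr$.
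Hence there is a largest $r>0$ with $\omega(r)\ge\lambda r^2$.
It satisfies $r\le m/\lambda$ and $\omega(r)=\lambda r^2$. Put
\[
R=r/\kappa\le D,\qquad h_x=h=\lambda R^2,\qquad M_x=M(x,h).
\]
Then $h\le m^2/(\kappa^2\lambda)$.
Maximality of $r$ gives $\omega(R)\le h$, so $B_R\subset M_x$.
By \eqref{upper},
\begin{equation}\label{stop-upper}
\Delta U\big(x+\tfrac14M_x\big)\le16\lambda|M_x|.
\end{equation}

For the lower bound, choose $z$ with $|z|\le r$ and $\delta_zU(x)=\lambda r^2=\kappa^2h$.
Note that $z\in\kappa M_x$.
Let $N=x+(\kappa^2/16)M_x$.
By \eqref{lipschitz},
\[
\delta_zU(y)\ge\kappa^2h-8h\frac{\kappa^2}{16}=\frac{\lambda r^2}2,\qquad y\in N.
\]
For a smooth convex function $W$, Taylor's formula gives
\[
\delta_zW(y)\le\frac{|z|^2}2\int_{-1}^1(1-|t|)\Delta W(y+tz)\,dt .
\]
Integrate this over $N$.
The sets $N+tz$, $|t|\le1$, lie in the compact set $x+\theta M_x$.
Applying the result to mollifications of $U$ and passing to the limit, we get
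\[
\frac{\lambda r^2}2|N|\le\frac{r^2}2\Delta U(x+\theta M_x).
\]
Since $|N|=c_0|M_x|$, this is (b) for the point $x$.
The set $Q_x=x+\theta M_x$ lies in $\Omega_{d/2}$, because $\theta D\le d/32$.

It remains to select the points.
Group them according to $2^{-j-1}<h_x\le2^{-j}$, where $j$ ranges over integers bounded from below.
For each $j$ in increasing order, choose a maximal collection from the $j$th group whose sets $Q_x$ are disjoint from each other and from those chosen earlier.
The resulting family is at most countable, as each $Q_x$ has interior points.

For every $y\in E_\lambda$ there are a chosen point $x$ with $h_y\le2h_x$ and a point $y'\in Q_x\cap Q_y$.
Let $h'=2h_x$.
Then $y'\in x+\theta M(x,h')$ and $y'\in y+\theta M(y,h')$.
Two applications of Lemma \ref{lem:slow} give
\[
M(y,h')\subset\tfrac32M(y',h')\subset3M(x,h').
\]
Together with \eqref{heights}, this yields
\[
y-x\in4\theta M(x,h')\subset8\theta M_x\subset\tfrac14M_x.
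\]
Thus the sets $x_i+\frac14M_i$ cover $E_\lambda$, and (c) follows from \eqref{stop-upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\lambda\ge\lambda_0$, where $C$ is large enough for Lemma \ref{lem:stopping} to apply and for the two further requirements below.
Take the family given by that lemma.
For each pair $(x_i,h_i)$, let $\ell_i$ be given by Lemma \ref{lem:caps}, and put
\[
S_i=\{y\in\Omega:\ell_i(y)>U(y)\}.
\]
These sets are convex, $Q_i\subset S_i$, and $|S_i|\le A^n|M_i|$.
In particular, they form a sparse family.

In the Dirichlet case we need $\ell_i\le0$ in $\Omega$, and so we must check that $(n+2)h_i\le|U(x_i)|$.
Since $u$ is convex and non-positive, $m\le4\sup_\Omega|u|/d$.
Inequality \eqref{harnack} applies to $u$ as well, and gives
\[
|U(x_i)|=|u(x_i)|\ge \frac{md^2}{4D}.
\]
As $h_i\le m^2/(\kappa^2\lambda)$, it suffices that $\lambda\ge4(n+2)Dm/(\kappa d)^2$.
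This is the first requirement on $C$.

Let $I$ be a non-empty finite set of indices, and define
\[
\varphi=\max_{i\in I}\frac{(\ell_i-U)_+}{h_i},\qquad V=U+\varepsilon\varphi,
\]
where $\varepsilon>0$ is so small that $A\varepsilon\le\varepsilon_0$ and $t_i:=2\varepsilon/h_i\le1$ for all $i\in I$.
The function
\[
W=U+2\varepsilon\varphi=\max\Big(U,\ \max_{i\in I}\big[(1-t_i)U+t_i\ell_i\big]\Big)
\]
is convex, and its gradient lies in $Z$ a.e.
The same holds for $V=\frac12(U+W)$, and moreover
\begin{equation}\label{half}
\Delta V\ge\tfrac12\Delta U.
\end{equation}
In $\Omega$ we have $V\le u+A\varepsilon$, and in the Dirichlet case also $V\le0$.
Hence $V$ is a cut with $|\nabla V|\le m$.

Let $\psi=(V-u)_+$.
Recall that $U\le u$ in $\Omega$, with equality on each $Q_i$.
By (i) and (iii) of Lemma \ref{lem:caps},
\begin{equation}\label{sandwich}
\frac\varepsilon2\sum_{i\in I}1_{Q_i}\le\psi\le A\varepsilon\,1_{\bigcup_{i\in I}S_i}\quad\text{in }\Omega.
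\end{equation}
Write $\Sigma=\sum_{i\in I}|M_i|$, which is finite.
By \eqref{half}, \eqref{sandwich} and part (b) of Lemma \ref{lem:stopping},
\[
\int_\Omega\psi\,d\Delta V\ge\frac{\varepsilon c_0\lambda}4\Sigma .
\]
By \eqref{sandwich} and \eqref{layer},
\[
\no\psi_{L^\infty}\le A\varepsilon,\qquad \no\psi_{L^1}\le A^{n+1}\varepsilon\Sigma,\qquad
\frac1\tau\int_{\Omega\setminus\Omega_{2\tau}}\psi\,dx\le\frac{2n}dA^{n+1}\varepsilon\Sigma
\]
for $2\tau<d$.
Inserting these bounds into Lemma \ref{lem:comparison} and dividing by $\varepsilon$, we find
\[
\frac{c_0\sigma\lambda}4\Sigma\le A^{n+1}\Big(2s+\frac{2n\Lambda}d\Big)\Sigma+A\Gamma^*(s).
\]
Choose $s=c_0\sigma\lambda/(32A^{n+1})$.
The second requirement on $C$ is that $\lambda\ge\lambda_0$ should imply $n\Lambda/d\le s$.
The first term on the right is then at most half of the left hand side, and so
\[
\lambda\Sigma\le\frac{8A}{c_0\sigma}\Gamma^*(s).
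\]
As $I$ was arbitrary, part (c) of Lemma \ref{lem:stopping} gives
\begin{equation}\label{bad}
\Delta u(E_\lambda)\le\frac{128A}{c_0\sigma}\Gamma^*(s).
\end{equation}

Now let $x\in\Omega_d\setminus E_\lambda$.
Then $B_R\subset M(x,\lambda R^2)$ for all $R\le D$.By \eqref{upper} with $N=B_R$, the upper density of $\Delta u$ at $x$ is at most $4^{n+2}\lambda$.
The differentiation lemma for Radon measures \cite[Lemma 2.13]{Mat} yields
\[
\Delta u(G\setminus E_\lambda)\le4^{n+2}\lambda|G|.
\]
Together with \eqref{bad} and the monotonicity of $\Gamma^*$, this proves \eqref{general}.

If $\Gamma(s)\to0$, then also $\Gamma^*(s)\to0$.
Taking $G$ to be a null set and letting $\lambda\to\infty$ shows that $\Delta u$ is absolutely continuous in $\Omega_d$.
The same is then true of $\nabla^2u$.
Finally, the choice $G=\Omega_d\cap\{\Delta u>C\lambda\}$ gives \eqref{tail}.
\end{proof}

\section{Applications}

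\subsection{Convex functions}

\begin{proof}[Proof of Theorem \ref{thm:functions}]
We use the free case for the first choice of $\mathcal K$ and the Dirichlet case for the second.
In the latter, $u\le0$ by convexity, and $0\in Y$ because $\nabla u$ has mean zero.

If $V$ is a cut, then $v=\max(u,V)$ belongs to $\mathcal K$, and both terms of its energy are integrable.
Since $v\ge u$,
\[
\int_\Omega f(v-u)\,dx\le s\no{v-u}_{L^1}+\no{v-u}_{L^\infty}\int_\Omega(f-s)_+\,dx.
\]
Thus $u$ is a $\Gamma$-quasiminimizer with $\Gamma(s)=\int_\Omega(f-s)_+\,dx$.
This function tends to zero at infinity, and $\Gamma^*(s)\le\int_\Omega(f_++g-s)_+\,dx$.

Put $\phi=C(f_++g)/\sigma$, with $C$ as in Theorem \ref{thm:general}.
Applying \eqref{tail} with $\lambda=\lambda_0+t$, we get
\[
\int_{\Omega_d}\Big(\Big(\frac{\Delta u}C-\lambda_0\Big)_+-t\Big)_+dx\le\int_\Omega(\phi-t)_+\,dx,\qquad t>0.
\]
By \eqref{majorization},
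\[
\no{\Delta u}_{L^p(\Omega_d)}\le C\no\phi_{L^p(\Omega)}+C\lambda_0|\Omega|^{1/p}.
\]
The theorem follows, since $|\nabla^2u|\le\Delta u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RC}]
Take $F(x,\xi)=w(x)(\frac12|\xi|^2-x\cdot\xi)$, $f=w$ and $u_0=0$. Then
\[
a(x,\xi)=w(x)(\xi-x),\qquad \dive_xa=\nabla w\cdot(\xi-x)-nw.
\]
At each level we may take $\sigma=\inf w$ and let $g$ be a multiple of $w+|\nabla w|\in L^p(\Omega)$.
Theorem \ref{thm:functions} applies.
\end{proof}

\subsection{Convex bodies}
Here the task is to transfer quasiminimality from a body to the function describing its lower boundary.

\begin{proposition}\label{prop:bodies}
Let $B_{r_0}\subset K\subset B_{R_0}$ be a convex body in $\R^{n+1}$, and let $\Gamma_0$ be non-increasing.
Suppose that
\begin{equation}\label{body-quasi}
P(K)\le P(K')+s\no{\rho_K-\rho_{K'}}_{L^1(\sn)}+\Gamma_0(s)\no{\rho_K-\rho_{K'}}_{L^\infty(\sn)}
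\end{equation}
for all $s>0$ and all convex bodies $K'$ with $(1-\varepsilon_1)K\subset K'\subset K$.
Let $\Omega$ be the interior of the projection of $K$ to $\rn$, and let
\[
u(x)=\min\{t:(x,t)\in K\},\qquad x\in\Omega.
\]
Then $u$ is a $\Gamma$-quasiminimizer in the free case, with
\[
F(\xi)=\sqrt{1+|\xi|^2},\qquad Y=\rn,\qquad \Gamma(s)=\frac{R_0}{r_0}\Gamma_0\big((r_0/2)^ns\big).
\]
\end{proposition}

\begin{proof}
The function $u$ is bounded and convex, and its graph has finite area.
Let $\varepsilon_0=r_0\min(\varepsilon_1,1/2)$, let $V$ be a cut, and put $v=\max(u,V)$ and $\eta=\no{v-u}_{L^\infty}$.
We may assume that $\eta>0$. Define
\[
K'=\{(x,t)\in K:t\ge V(x)\}.
\]

If $(x,t)\in(1-\eta/r_0)K$, then $x\in\Omega$ and $(x,t-\eta)\in K$.
Hence $t\ge u(x)+\eta\ge V(x)$.
This shows that $(1-\eta/r_0)K\subset K'$, and consequently
\[
\no{\rho_K-\rho_{K'}}_{L^\infty}\le \frac{R_0}{r_0}\eta,\qquad\rho_{K'}\ge\frac{r_0}2.
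\]
Polar coordinates and Fubini's theorem give
\[
(r_0/2)^n\no{\rho_K-\rho_{K'}}_{L^1}\le|K\setminus K'|\le\no{v-u}_{L^1}.
\]

Every point of $\partial K'$ lies either on $\partial K$ or on the graph of $V$ over $\{x\in\Omega:V>u\}$.
The graph of $u$ over this set is a part of $\partial K$ that does not meet $K'$. Therefore
\[
P(K')-P(K)\le\int_\Omega F(\nabla v)-F(\nabla u)\,dx.
\]
Now \eqref{quasi} follows from \eqref{body-quasi}.
\end{proof}

In the situation of the proposition, apply Theorem \ref{thm:general} with $d=r_0/2$.
We have $D\le2R_0$ and $m\le16R_0/r_0$, so we can take $\Lambda=1$, $g=0$ and $\sigma$ depending only on $R_0/r_0$.
If $\Gamma_0$ tends to zero at infinity, then $u$ is of class $W^{2,1}$ in $\{|x|<r_0/2\}$ and
\begin{equation}\label{body-tail}
\int_{\{|x|<r_0/2\}}(\Delta u-C\lambda)_+\,dx\le C\,\Gamma_0(\lambda/C),\qquad\lambda\ge C,
\end{equation}
where $C=C(n,r_0,R_0)$.

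The hypothesis is invariant under rotations.
The graph of $u$ over $\{|x|<r_0/2\}$ contains every point of $\partial K$ whose direction is within an angle $c(r_0,R_0)>0$ of $-e_{n+1}$.
Thus $\partial K$ is covered by a number of such graphs that depends only on $n$, $r_0$ and $R_0$.

\begin{proof}[Proof of Theorem \ref{thm:bodies}]
Condition \eqref{body-quasi} holds with $\Gamma_0(s)=\int_{\sn}(f-s)_+$.
As in the proof of Theorem \ref{thm:functions}, \eqref{body-tail} and \eqref{majorization} bound the $L^p$ norm of $\nabla^2u$ in each chart by $C(1+\no f_{L^p})$.
In these charts $|\mathrm{II}|\le|\nabla^2u|$, and the area element is bounded.
Summing over the charts completes the proof.
\end{proof}

For Corollary \ref{cor:drops} we quote two facts from potential theory.
Let $n\ge2$, and let $K'\subset\R^{n+1}$ be a convex body with $B_{r_0/2}\subset K'\subset B_{R_0}$.
Let $\Phi_{K'}$ be its capacitary potential, so that $\mu_{K'}=-\Delta\Phi_{K'}$ has total mass $\capa(K')$.
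There are constants $p>1$ and $C,c>0$, depending only on $n$, $r_0$ and $R_0$, with the following properties.
The radial projection of $\mu_{K'}$ to $\sn$ has a density $k_{K'}$ with
\begin{equation}\label{dahlberg}
\no{k_{K'}}_{L^{2p}(\sn)}\le C,
\end{equation}
and, with $\mathcal M$ the Hardy--Littlewood maximal operator on $\sn$,
\begin{equation}\label{green}
1-\Phi_{K'}\big((\rho_{K'}(e)+t)e\big)\le Ct\,\mathcal Mk_{K'}(e),\qquad e\in\sn,\ 0\le t\le c.
\end{equation}
Indeed, inversion maps the exterior of $K'$ to a bounded starlike Lipschitz domain with controlled constants, punctured at the origin.
The Kelvin transform of $1-\Phi_{K'}$ is a multiple of the Green function with pole at the origin.
Then \eqref{dahlberg} is Dahlberg's theorem on harmonic measure with its usual self-improvement, and \eqref{green} follows from the comparison of the Green function with harmonic measure.
See \cite{Dah} and \cite[Chapters 1 and 2]{Ken}.

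\begin{proof}[Proof of Corollary \ref{cor:drops}]
After a translation, $B_{r_0}\subset K\subset B_{R_0}$ for some $r_0,R_0>0$.
Let $K'$ be a convex body with $(1-\varepsilon_1)K\subset K'\subset K$, where $\varepsilon_1$ is small.
Constants below may depend on $K$ and $\beta$, but not on $K'$.

Choose $t\ge1$ with $|tK'|=|K|$. Then $t-1\le C|K\setminus K'|$.
Comparing $K$ with $tK'$ and using $\capa(tK')\ge\capa(K')$, we obtain
\[
P(K)\le P(K')+C|K\setminus K'|+C\big(\capa(K)-\capa(K')\big).
\]
Since $\Phi_K=1$ on $K'$, we have $\int\Phi_{K'}\,d\mu_K=\int\Phi_K\,d\mu_{K'}=\capa(K')$.
By \eqref{green},
\[
\capa(K)-\capa(K')=\int(1-\Phi_{K'})\,d\mu_K\le C\int_{\sn}(\rho_K-\rho_{K'})\,k_K\,\mathcal Mk_{K'} .
\]
Hence
\[
P(K)\le P(K')+\int_{\sn}f_{K'}(\rho_K-\rho_{K'}),\qquad f_{K'}=C(1+k_K\mathcal Mk_{K'}).
\]
By \eqref{dahlberg}, H\"older's inequality and the maximal theorem, $\no{f_{K'}}_{L^p}\le C$.
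Thus $\int_{\sn}(f_{K'}-s)_+\le Cs^{1-p}$, and \eqref{body-quasi} holds with $\Gamma_0(s)=Cs^{1-p}$.
Multiplying \eqref{body-tail} by $\lambda^{q-2}$ and integrating over $\lambda\ge C$ shows that $\Delta u\in L^q$ in each chart, for every $1<q<p$.
\end{proof}

\section{Case of divergence form data}

The global estimate uses a different competitor, which lowers $u$ instead of raising it.
The argument is a form of the Lipschitz truncation method, as in Lewis \cite{Lew}.
A convex function can be truncated exactly on the set where its gradient is large, without increasing the Lipschitz constant beyond the truncation level.
This is why no maximal function and no restriction on the weight appear.

\begin{proof}[Proof of Theorem \ref{thm:projection}]
Convex combinations of competitors are competitors. Hence
\begin{equation}\label{vi}
\int_\Omega(\nabla u-H)\cdot(\nabla u-\nabla v)\,w\,dx\le0
\end{equation}
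for every convex $v$ with $\nabla v\in L^2(w\,dx)$.
The choice $v=0$ proves the case $p=2$.

Let $p>2$, and put $G=|\nabla u|$. For $\lambda>0$, define
\[
u_\lambda(x)=\inf_{y\in\Omega}\big(u(y)+\lambda|x-y|\big).
\]
This function is finite, convex and $\lambda$-Lipschitz, and $u_\lambda\le u$.
If $u$ is differentiable at $x$ and $G(x)\le\lambda$, then $u_\lambda(x)=u(x)$.
Therefore $\nabla u_\lambda=\nabla u$ a.e.\ on $\{G\le\lambda\}$, and \eqref{vi} with $v=u_\lambda$ gives
\[
\int_{\{G>\lambda\}}G(G-\lambda)\,w\,dx\le\int_{\{G>\lambda\}}|H|(G+\lambda)\,w\,dx .
\]
Multiply by $\lambda^{p-3}$ and integrate over $0<\lambda<T$.
With $G_T=\min(G,T)$, we find
\[
\Big(\frac1{p-2}-\frac1{p-1}\Big)\int_\Omega G^2G_T^{p-2}w\,dx
\le\Big(\frac1{p-2}+\frac1{p-1}\Big)\int_\Omega|H|\,G\,G_T^{p-2}w\,dx .
\]
Both integrals are finite, and the quotient of the two constants is $2p-3$.
The inequalities of Cauchy--Schwarz and H\"older yield
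\[
\no{G_T}_{L^p(w\,dx)}^p\le\int_\Omega G^2G_T^{p-2}w\,dx
\le(2p-3)^2\no H_{L^p(w\,dx)}^2\no{G_T}_{L^p(w\,dx)}^{p-2}.
\]
The theorem follows on letting $T\to\infty$.
\end{proof}

\end{document}
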